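\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pt}[1]{\langle #1\rangle}

\title{Diffusive Busemann Increments and the KPZ Exponents\\ in Lattice First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Busemann increments in lattice first passage percolation with general i.i.d.\ weights are at most diffusive, up to logarithms. This holds in the planar directed model and in the undirected model in every dimension. Consequently, in every direction of curvature, and so for almost every slope, point-to-plane passage times fluctuate by at most $n^{1/3}$ and their geodesics by at most $n^{2/3}$, again up to logarithms. In the directed model we also prove a diffusive lower bound. It implies that near almost every direction the mean passage time exceeds the limit shape by $cn^{1/3}$, and that the fluctuation and wandering exponents are exactly $1/3$ and $2/3$ wherever the curvature of the shape is positive and finite. The proofs rest on cutting the environment along a competition interface, and use no integrability.
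\end{abstract}

\tableofcontents

\section{Introduction}

In first passage percolation (FPP) one places independent weights on a lattice and studies the least total weight $L(z,z')$ of a path from $z$ to $z'$. In the plane, it has been predicted since \cite{HHF,KPZ} that over a distance $n$ the passage time fluctuates by $n^{\chi}$ and the optimal path wanders by $n^{\xi}$, with $\chi=1/3$ and $\xi=2/3$. The prediction combines two relations. The first, $\chi=2\xi-1$, reflects the curvature of the limit shape, and conditional versions of it are known \cite{NP,Cha,AD}. The second, $2\chi=\xi$, expresses that the \emph{Busemann increments}
\[
L(o,z')-L(o,z),\qquad o\text{ distant},
\]
fluctuate on the scale $|z'-z|^{1/2}$ when $z'-z$ is transversal.

In solvable models these increments form an explicit random walk, and the exponents can be deduced from this fact \cite{CG,BCS}; see \cite{Joh} for the route through exact formulas. Even the joint law over all directions is known in such cases, by Fan and Sepp\"al\"ainen \cite{FS} for exponential last passage percolation and by McKeown \cite{McK} for several directed FPP models. For general weights there is an existence theory \cite{New,DH,GRS,McK}, but it carries no estimate of the fluctuations. Alevy and Krishnan \cite{AK} approach the question through the correlation of adjacent increments, and Gangopadhyay \cite{Gan} relates it, under unproved hypotheses, to the ratio $\chi/\xi$.

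The bounds for general lattice weights have accordingly stayed far from the prediction. Kesten \cite{Kes} showed that the variance is $O(n)$. This was improved to $O(n/\log n)$ in \cite{BKS,BR,DHS}, with a directed version in \cite{Gra}. In directions of curvature, Newman and Piza \cite{NP} obtained $\xi\le3/4$ and, in the plane, $\chi\ge1/8$. The gap between the mean passage time and the limit shape is $O(\sqrt n\log n)$ \cite{Ale} and diverges \cite{Nak}. There has lately been progress on the shape itself, with strict convexity and differentiability announced for exponential FPP \cite{OAI} and differentiability proved for the corner growth model \cite{JRS}.

We prove that the increments are at most diffusive, up to logarithms and with no assumption on the limit shape. We do so both for planar directed FPP with bounded vertex weights and for undirected FPP on $\bZ^d$. The bounds $\chi\le1/3$ and $\xi\le2/3$ follow for point-to-plane passage times in every direction of curvature. In the directed model we obtain the reverse inequality too. This gives an unconditional lower bound of order $n^{1/3}$ on the error in the shape theorem, and reduces the conjecture $\chi=1/3$, $\xi=2/3$ in a given direction to the curvature of the shape in that direction. We do not prove this curvature, and we say nothing about limiting distributions.

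The main idea is a coupling. Let two targets compete for the lattice, one of them with a handicap $\kappa$. Their territories can be explored so that the owner of each weight is known before the weight is seen. We may therefore slide one territory a unit towards the other without changing the law of the environment. The winning geodesic survives this operation unless it touches the interface, and then the contest must have been close. The outcome is a heat inequality for the law of the increment, in which the distance between the targets plays the part of time.

Competition interfaces go back to \cite{HP,FP}. The thought that variance is created only where two paths meet was prompted by the integration by parts of Gu and Quastel \cite{GQ} for the KPZ equation. In passing from increments to exponents we adapt the comparison of nearby slopes in \cite{CG,BCS}, the use of disjoint tubes in \cite{Cha}, and the block decomposition of \cite{Ale}.

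\section{Definitions and main results}

\subsection{The models}

We write vertices as $z=(t,x)\in\bZ\times\bZ^{d-1}$ and call $t$ the \emph{level} of $z$. The passage time $L(z,z')$ is the least weight of an admissible path from $z$ to $z'$, or $\infty$ if there is none. A minimising path is a \emph{geodesic}. We treat two models, and a statement which names neither applies to both.

\begin{assumption}[Undirected model]
Here $d\ge2$ and all nearest neighbour paths are admissible. The edges carry i.i.d.\ weights $W\ge0$ with $\bE e^{\lambda W}<\infty$ for some $\lambda>0$, and $\bP(W=0)$ is less than the bond percolation threshold of $\bZ^d$.
\end{assumption}

\begin{assumption}[Directed model]
Here $d=2$, and the admissible steps are $e_1=(1,1)$ and $e_2=(1,0)$. The vertices carry i.i.d.\ weights with a continuous distribution on $[0,1]$ whose support contains $0$. The weight of a path is the sum over its vertices, the first excluded.
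\end{assumption}

In the coordinates $\pt{i,j}=ie_1+je_2=(i+j,i)$, the directed paths are the usual up-right paths. Thus the directed model is the vertex-weight case of the setting in \cite{McK}. Up to an affine change of the weights, it is the corner growth model with an arbitrary bounded continuous weight distribution.

Throughout, $n$ is a large parameter and $\Lambda$ stands for $(\log n)^C$. The constants $C,c>0$, including the one in $\Lambda$, may change from line to line. They depend only on the model and on the slopes or direction fixed in the statement. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C\exp(-c\log^2n)$. This is preserved by intersecting $n^{C\log\log n}$ events and by replacing $n$ with a fixed power of $n$.

\subsection{The limit shape and its slopes}

Let $\ell(v)=\lim n^{-1}L(0,(n,\lfloor nv\rfloor))$, where $v\in\bR^{d-1}$ in the undirected model and $v\in[0,1]$ in the directed model. This function is convex and continuous \cite{ADH,Mar}. Its dual is the concave function
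\[
f(a)=\min_v\{\ell(v)-a\cdot v\},\qquad a\in\cA.
\]
We call $a$ a \emph{slope}, and a minimiser $v$ a direction \emph{dual} to $a$.

In the undirected model, let $\mu$ be the time constant norm and put $\cA=\{a:a\cdot x<\mu(0,x)\text{ for all }x\ne0\}$. Convexity and symmetry give $\mu(t,x)\ge\mu(0,x)$. Hence, locally uniformly in $a\in\cA$,
\begin{equation}\label{eq:coercive}
\mu(t,x)-a\cdot x\ge c|(t,x)|,\qquad\text{and in particular }f(a)>0.
\end{equation}
In the directed model put $\cA=\bR$. If $\bar w$ and $\varsigma^2$ are the mean and variance of a weight, then by \cite[Theorem 2.4]{Mar}
\begin{equation}\label{eq:martin}
\ell(v)=\ell(1-v)=\bar w-(2\varsigma+o(1))\sqrt v\qquad\text{as }v\downarrow0.
\end{equation}
So every dual direction lies in $(0,1)$.

For $z=(t,x)$ and $z'=(t',x')$, define the \emph{excess} and the centred \emph{point-to-plane passage time} by
\[
\cE_a(z,z')=L(z,z')-(t'-t)f(a)-a\cdot(x'-x),\qquad Y_a(z)=\min_{y}\cE_a\big((0,y),z\big).
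\]
The excess is subadditive, and additive along geodesics. The law of $Y_a(t,x)$ does not depend on $x$.

Given $a$ and a dual direction $v$, set
\[
X(z,z')=x'-x-(t'-t)v,\qquad \psi(b)=f(a)-(b-a)\cdot v-f(b),\qquad\Psi(\delta)=\max_{|b-a|\le\delta}\psi(b).
\]
We will refer to the following two conditions, each required only for $u$ near $0$:
\begin{align}
\ell(v+u)-\ell(v)-a\cdot u&\ge c|u|^2,\label{eq:LC}\\
\ell(v+u)-\ell(v)-a\cdot u&\le C|u|^2.\label{eq:UC}
\end{align}
The first says that $v$ is a direction of curvature in the sense of \cite{NP}. The Legendre transform of the left side is $\psi(a+\cdot)\ge0$. Therefore \eqref{eq:LC} is equivalent to $\Psi(\delta)=O(\delta^2)$, and \eqref{eq:UC} gives $\psi(b)\ge c|b-a|^2$ near $a$. By Alexandrov's theorem on second derivatives of convex functions, \eqref{eq:LC} holds for almost every slope and \eqref{eq:UC} for almost every direction. It is conjectured that both always hold for continuous weights.

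\subsection{Diffusivity of the increments}

The quantities $Y_a(t,x)-Y_a(t,0)+a\cdot x$ are the Busemann increments of slope $a$ seen from distance $t$. Their weak limits, after averaging over $t$, are the generalised Busemann functions.

\begin{theorem}\label{thm:diffusive}
Uniformly for $a$ in a compact subset of $\cA$, for $0\le t\le n$ and for $|x|\le n$,
\[
|Y_a(t,x)-Y_a(t,0)|\le\Lambda|x|^{1/2}\qquad\text{w.o.p.}
\]
\end{theorem}

\subsection{Upper bounds on fluctuations}

Theorem~\ref{thm:diffusive} bounds the fluctuations at any slope in terms of the limit shape alone.

\begin{theorem}\label{thm:upper}
Fix $a\in\cA$ and a dual direction $v$. There is $\delta_0>0$ such that the following holds for $\delta\in[1/n,\delta_0]$, with
\[
\sigma=\sigma(n,\delta)=\delta^{-1}+\big(n\Psi(\delta)/\delta\big)^{1/2}.
\]
W.o.p.\ we have $|Y_a(n,0)|\le\Lambda\sigma$, and $|X(z,(n,0))|\le\Lambda\sigma^2$ for each vertex $z$ on a geodesic for $Y_a(n,0)$.
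\end{theorem}

Taking $\delta=n^{-1/3}$, and using the moment bound in Lemma~\ref{lem:apriori} on the exceptional event, gives the following.

\begin{corollary}\label{cor:upper}
For every slope satisfying \eqref{eq:LC}, and so for almost every $a\in\cA$, w.o.p.\ $|Y_a(n,0)|\le\Lambda n^{1/3}$ and the geodesics stay within $\Lambda n^{2/3}$ of a deterministic line. Moreover,
\[
\Var Y_a(n,0)\le n^{2/3}(\log n)^C.
\]
\end{corollary}

\subsection{Lower bounds and the exponents}

Our first lower bound needs no unproved hypothesis and loses no logarithm.

\begin{theorem}\label{thm:mean}
In the directed model, let $v\in(0,1)$ satisfy \eqref{eq:UC}, as almost every $v$ does. Then for all large $n$,
\[
\max_{|y-nv|\le n^{2/3}}\Big(\bE L\big(0,(n,y)\big)-n\ell(y/n)\Big)\ge cn^{1/3}.
\]
\end{theorem}

For the last result, write $L_n=L(0,(n,\lfloor nv\rfloor))$, and let $D_n$ be the maximum of $|X(0,z)|$ over vertices $z$ of the corresponding geodesics.

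\begin{theorem}\label{thm:kpz}
Suppose that \eqref{eq:LC} and \eqref{eq:UC} hold for a slope $a\in\cA$ and its dual direction $v$.
\begin{enumerate}
\item[(i)] In both models, w.o.p.\ $|L_n-n\ell(v)|\le\Lambda n^{1/3}$ and $D_n\le\Lambda n^{2/3}$.
\item[(ii)] In the directed model, for all large $n$,
\[
\frac{n^{2/3}}{(\log n)^C}\le\Var L_n\le n^{2/3}(\log n)^C,\qquad
\frac{n^{2/3}}{(\log n)^C}\le\bE D_n\le n^{2/3}(\log n)^C.
\]
\end{enumerate}
\end{theorem}

\subsection{Outline of the rest of the paper}

Section~\ref{sec:cut} constructs the coupling and proves Theorem~\ref{thm:diffusive}. Section~\ref{sec:upper} deduces Theorems~\ref{thm:upper} and~\ref{thm:kpz}(i). In Section~\ref{sec:lower} we pull the two territories apart instead of pushing them together, which yields Theorems~\ref{thm:mean} and~\ref{thm:kpz}(ii). Two coarse estimates used along the way are proved in Appendix~\ref{app}, independently of the rest.

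\section{Cutting along the competition interface}\label{sec:cut}

Fix $a$, a level $t\le n$ and a coordinate unit vector $e\in\bZ^{d-1}$, with $e=1$ in the directed model. We drop the subscript $a$ in this section. Put $Z_k=Y(t,ke)-Y(t,0)$, which has mean zero.

\begin{proposition}\label{prop:coupling}
There are $k_0\le\Lambda$ and $1\le g\le\Lambda$ with the following properties. If $k\le k_0$, then $|Z_k|\le g$ w.o.p. If $k_0<k\le n$ and $\kappa\in\bR$, then the environment can be coupled with a second one of the same law, with passage times $Y'$, so that w.o.p.
\begin{equation}\label{eq:coupling}
\min\{Y'(t,0)+\kappa,\,Y'(t,(k-1)e)\}\le\min\{Y(t,0)+\kappa,\,Y(t,ke)\}+g\,\mathbf 1\{|Z_k-\kappa|\le g\}.
\end{equation}
The exceptional probability is uniform in $k$ and $\kappa$.
\end{proposition}

In what follows we abbreviate
\[
q=(t,0),\quad q'=(t,ke),\qquad F=Y(q),\quad G=Y(q'),\qquad F'=Y'(q),\quad G'=Y'(t,(k-1)e).
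\]

\subsection{A heat inequality}

We first explain why the proposition suffices.

\begin{lemma}\label{lem:heat}
Let $g\ge1$ and $\epsilon\ge0$. Suppose that integrable variables $Z_{k_0},\dots,Z_k$, with $0\le k_0<k$, satisfy $\bE(|Z_{k_0}|-g)^+\le\epsilon$ and
\begin{equation}\label{eq:heat}
\bE|Z_j-\kappa|\le\bE|Z_{j-1}-\kappa|+g\,\bP(|Z_j-\kappa|\le g)+\epsilon
\end{equation}
for all $k_0<j\le k$ and $\kappa\in\bR$. Then for $u>0$,
\[
\bP(|Z_k|\ge u)\le8\exp\Big(-\frac{u}{2g\sqrt k}\Big)+2(k+1)\epsilon.
\]
\end{lemma}

\begin{proof}
Put $\lambda=1/(2g\sqrt k)$. Let $\Phi$ be the $C^1$ function which equals $\cosh(\lambda x)$ on $[-u,u]$ and is affine on either side. Up to an additive constant, $\Phi(x)=\frac12\int\Phi''(\kappa)|x-\kappa|\,d\kappa$. Also $\Phi''(\kappa)\le\lambda^2e^{\lambda g}\Phi(x)$ whenever $|x-\kappa|\le g$. Since $g^2\lambda^2e^{\lambda g}\le1/(2k)$, integrating \eqref{eq:heat} against $\frac12\Phi''$ gives
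\[
\bE\Phi(Z_j)\le\bE\Phi(Z_{j-1})+\frac1{2k}\bE\Phi(Z_j)+\epsilon\cosh(\lambda u).
\]
We have $\bE\Phi(Z_{k_0})\le2+\epsilon\cosh(\lambda u)$ and $(1-\frac1{2k})^{-k}\le2$. Hence $\bE\Phi(Z_k)\le4+2(k+1)\epsilon\cosh(\lambda u)$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffusive}]
Take expectations in \eqref{eq:coupling}, using $2\min\{F+\kappa,G\}=F+\kappa+G-|G-F-\kappa|$. The variables $F,G,F',G'$ have the same mean, and $G'-F'$ has the law of $Z_{k-1}$. The two minima never differ by more than $|F'-F|+|G'-G|$. So by Cauchy--Schwarz and Lemma~\ref{lem:apriori}, the exceptional event contributes at most $\epsilon=C\exp(-c\log^2n)$. This is \eqref{eq:heat} with $2g$ in place of $g$, and the hypothesis on $Z_{k_0}$ follows in the same way. Lemma~\ref{lem:heat} with $u=g\sqrt k\log^2n$ proves the theorem for $x=ke$. For general $x$, use stationarity and change one coordinate at a time.
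\end{proof}

\subsection{The coupling in the directed model}

We use the usual path-crossing argument \cite{AW}: if geodesics from $z_1$ to $q_1$ and from $z_2$ to $q_2$ share a vertex, then
\begin{equation}\label{eq:crossing}
L(z_1,q_2)+L(z_2,q_1)\le L(z_1,q_1)+L(z_2,q_2).
\end{equation}
The same inequality holds for the excess.

\begin{proof}[Proof of Proposition~\ref{prop:coupling}, directed model]
By Lemma~\ref{lem:runs} there is $m\le\Lambda$ such that, w.o.p., no geodesic for $Y(s,x)$ with $s\le n$ and $|x|\le2n$ has more than $m$ equal steps in a row. The estimates below are made on this event. It gives
\begin{equation}\label{eq:lipschitz}
|Y(s,x+1)-Y(s,x)|\le m+1+|a|.
\end{equation}
Indeed, we move the endpoint of a geodesic one unit to the right by turning its last $e_2$ step into $e_1$, or by translating it if there is no such step. At most $m+1$ vertices change. The move to the left is symmetric. So the first assertion holds with $k_0=m+1$ and $g=2(m+1)(m+1+|a|)$.

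\emph{The new environment.} Let $k\ge m+2$. Put $A(z)=\cE(z,q)+\kappa$ and $B(z)=\cE(z,q')$, and call $z$ \emph{right} if $B(z)<A(z)$. By \eqref{eq:crossing}, the right vertices of level $s\in[0,t]$ form an interval $\{(s,x):x_s<x\le k\}$. It contains $(s,k)$, which cannot reach $q$. On each level $s\in[1,t]$, delete the weight at $(s,x_s)$ and move all weights beyond it one unit to the left. Now $x_s$ is a function of the levels above $s$. Conditionally on those levels, the new level $s$ is therefore still i.i.d. So the new environment has the correct law.

\emph{Comparing passage times.} If $G<F+\kappa$, then every vertex of the geodesic for $G$ is right. Its translate has the same excess in the new environment, and $G'\le G$.

Suppose that $F+\kappa\le G$. The geodesic $\gamma$ for $F$ has no right vertex, so on each level $s$ it lies at or to the left of $x_s$. If it avoids all the vertices $(s,x_s)$, then $F'\le F$. Otherwise let $z=(s,x_s)$ be the first one it visits, and let $\tilde z=(s,x_s+1)$, which is right.

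The path $\gamma$ takes an $e_1$ step after $z$. For if not, then $x_s=0$ and $t-s\le m<k-1$, so $\tilde z$ could not reach $q'$. A path of $e_2$ steps from $\tilde z$ thus joins $\gamma$ after at most $m$ new vertices, and
\[
B(\tilde z)<A(\tilde z)\le A(z)+m+|a|.
\]
In the new environment, follow $\gamma$ as far as $z$, where only the last weight has changed, and continue along the translate of the geodesic from $\tilde z$ to $q'$. As $Y(z)+A(z)=F+\kappa$, we get
\[
G'\le Y(z)+1+B(\tilde z)\le F+\kappa+g.
\]
In the original environment, \eqref{eq:lipschitz} gives $G\le Y(\tilde z)+B(\tilde z)\le F+\kappa+g$. So the indicator in \eqref{eq:coupling} equals one, and \eqref{eq:coupling} holds in every case.
\end{proof}

\subsection{The coupling in the undirected model}

Without directedness the territories cannot be found level by level, and we explore them in order of distance instead. The next lemma justifies this, and will be used again in Section~\ref{sec:lower}.

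\begin{lemma}\label{lem:rearrange}
Suppose that members of a countable i.i.d.\ family are inspected one at a time, without repetition. On the basis of the values seen so far, we choose the next index and also decide either to discard its value or to copy it to a specified unoccupied position. Positions which are never occupied are filled from an independent copy of the family. Then the new family has the same law as the old.
\end{lemma}

\begin{proof}
Fix bounded functions $\phi_i$, indexed by finitely many positions. Form the product whose $i$-th factor is $\phi_i$ of the value at $i$ if $i$ is currently occupied, and $\bE\phi_i(W)$ if not. This is a bounded martingale. The expectation of its limit is $\bE\prod_i\phi_i(W'_i)$, where $W'$ is the new family, and its initial value is $\prod_i\bE\phi_i(W)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}, undirected model]
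Take $k_0=0$, and measure distances in the $\ell^1$ norm. By Lemma~\ref{lem:apriori} there are $c_0,C_0>0$ and $\Lambda_0\le\Lambda$ such that w.o.p.
\begin{equation}\label{eq:coarse}
c_0|z-z'|-\Lambda_0\le L(z,z')\le C_0|z-z'|+\Lambda_0
\end{equation}
throughout $[-n^2,n^2]^d$, and all geodesics considered below lie within distance $Cn$ of the origin. Choose an integer $R\le\Lambda$ with
\[
R\ge3C_0+\Lambda_0,\qquad c_0(R-3)>3C_0+2\Lambda_0.
\]

\emph{The exploration.} Let $V(z)=\min\{L(z,q)+\kappa+a\cdot ke,\ L(z,q')\}$. Then
\begin{equation}\label{eq:Mformula}
M:=\min\{F+\kappa,G\}=\min_y\{V(0,y)+a\cdot y\}-a\cdot ke-tf(a).
\end{equation}
Compute $V$ by Dijkstra's algorithm from the two sources $q$ and $q'$, breaking ties by a fixed rule. Vertices are \emph{settled} one at a time in nondecreasing order of $V$. When a vertex is settled, it inspects those of its edges which have not been inspected already. At that moment it is joined by a \emph{tree path} of settled vertices to a source realising $V$, which we call its \emph{root}. Each edge of a tree path is inspected by its endpoint nearer the root.

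Call a vertex $z$ with root $q$ \emph{blocked} if, at the moment it is settled, one of the following holds:
\begin{enumerate}
\item[(a)] a settled vertex with root $q'$ lies within distance $R$ of $z$;
\item[(b)] $|z-q'|\le R$ and $V(z)\ge-R$.
\end{enumerate}
A weight inspected by a vertex with root $q'$ is copied to the edge translated by $(0,-e)$. A weight inspected by an unblocked vertex with root $q$ is copied to its own edge. We discard the weights inspected by blocked vertices, and any weight whose destination is occupied. By Lemma~\ref{lem:rearrange} the new environment has the correct law, so we may assume that it also satisfies \eqref{eq:coarse}.

\emph{Only blocked vertices lose their edges.} If two weights have the same destination, their inspecting vertices have different roots and are within distance $3$. By (a), an unblocked vertex with root $q$ thus never finds a destination occupied. Suppose that a vertex $z'$ with root $q'$ and $|z'|\le Cn$ does. Then an unblocked vertex $z$ with root $q$ and $|z-z'|\le3$ was settled earlier, and
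\[
0\le V(z')\le V(z)+3C_0+\Lambda_0.
\]
If $|z-q'|\le R$, then (b) holds. Otherwise the tree path of $z'$ contains a vertex $z''$ at distance exactly $R$ from $z$, and
\[
V(z'')=V(z')-L(z'',z')\le V(z)+3C_0+2\Lambda_0-c_0(R-3)<V(z).
\]
Then $z''$ was settled before $z$, and (a) holds. Both cases contradict $z$ being unblocked. Hence the tree paths to $q'$ that we use appear, translated, in the new environment.

\emph{Comparing passage times.} Let $z_0=(0,y)$ attain the minimum in \eqref{eq:Mformula}. If its root is $q'$, the translated tree path gives $G'\le M$. Suppose its root is $q$, so that $M=F+\kappa$. If its tree path has lost no edge, then $F'+\kappa\le M$.

Otherwise, follow the tree path from $z_0$ as far as the first lost edge, and let $z$ be the blocked vertex which inspected that edge. In both cases (a) and (b) there is a vertex $\tilde z$ within distance $R$ of $z$, together with a path from $\tilde z$ to $q'$ of weight at most $V(z)+R$ whose translate is present in the new environment. In case (b) this is the trivial path at $\tilde z=q'$. The intact part of the path from $z_0$ has weight at most $V(z_0)-V(z)$, and by \eqref{eq:coarse} it can be joined to $\tilde z-(0,e)$ at cost at most $CR$. Therefore $G'\le M+CR$.

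In the original environment, the route from $z_0$ through $z$ and $\tilde z$ to $q'$ gives $G\le M+CR$. So \eqref{eq:coupling} holds with $g=CR$.
\end{proof}

\begin{remark}
If the undirected weights lie in a compact subset of $(0,\infty)$, then \eqref{eq:coarse} holds surely and everywhere with $\Lambda_0=0$. The proof then has $g$ constant and $\epsilon=0$. It gives $\Var(Y_a(t,x)-Y_a(t,0))\le C|x|$ uniformly in $t$, and so the same bound for the generalised Busemann functions.
\end{remark}

\section{From increments to passage times}\label{sec:upper}

Fix $a\in\cA$ and a dual direction $v$. Choose $\delta_0\le1$ so that the closed ball of radius $\delta_0$ about $a$ lies in $\cA$. Slopes in this ball are compared through the identity
\begin{equation}\label{eq:tilt}
\cE_b(z,z')=\cE_a(z,z')-(b-a)\cdot X(z,z')+(t'-t)\psi(b).
\end{equation}

\subsection{Point-to-plane times}

\begin{lemma}\label{lem:allpaths}
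Let $m\le n$, and suppose that $Y_b(t,0)\ge-u$ w.o.p.\ for each $0\le t\le m$, where $u\ge0$. Then w.o.p.\ $\cE_b(z,z')\ge-Cu$ for all $z,z'\in[-n^2,n^2]^d$ whose levels differ by at most a fixed multiple of $m$.
\end{lemma}

\begin{proof}
If $0\le t'-t\le m$, then $\cE_b(z,z')$ is bounded below by a translate of $Y_b(t'-t,0)$, and we take a union bound over translates. For larger $t'-t$, cut the geodesic where it first reaches the levels $t+m,t+2m,\dots$. The cut points lie in a box of polynomial size by Lemma~\ref{lem:apriori}. The case $t'<t$ arises only in the undirected model, where it follows by reflecting the first coordinate, since $f(b)>0$.
\end{proof}

\begin{proposition}\label{prop:bootstrap}
Let $m\le n$, $\delta\in[1/n,\delta_0]$ and $\sigma=\sigma(m,\delta)$. Uniformly for $|b-a|\le\delta/2$ and $0\le t\le m$, we have $|Y_b(t,0)|\le\Lambda\sigma$ w.o.p.
\end{proposition}

\begin{proof}
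By Lemma~\ref{lem:apriori} we may assume that $m$ exceeds the power of $\log n$ appearing there. Let $J=\lceil\log_2\log n\rceil$ and $\delta'=\delta/(2J)$. We show by downward induction on $j$ that
\begin{equation}\label{eq:induction}
|Y_b(t,0)|\le u_j\quad\text{w.o.p.},\qquad\text{for }|b-a|\le\delta/2+j\delta'\text{ and }0\le t\le m,
\end{equation}
where $u_J=\Lambda\sigma\sqrt n$ and $u_j=\Lambda(\sigma^2+\sigma u_{j+1})^{1/2}$, with $\Lambda$ independent of $j$. Each step multiplies the exceptional probability by at most $n^C$, which is harmless over $J$ steps. The case $j=J$ is Lemma~\ref{lem:apriori}. Assume \eqref{eq:induction} for $j+1$, put $u=u_{j+1}$, and take $b$ in the range for $j$.

\emph{The geodesic stays in a tube.} Let $q=(t,0)$, and let $z$ be a vertex of a geodesic for $Y_b(q)$ which starts at $z_0$. This geodesic stays within $Cm$ of $q$, so Lemma~\ref{lem:allpaths} gives
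\[
\cE_b(z,q)=Y_b(q)-\cE_b(z_0,z)\le Cu.
\]
The same lemma gives $\cE_{b'}(z,q)\ge-Cu$ for $b'=b\pm\delta'e$, with $e$ any coordinate vector. Subtracting and using \eqref{eq:tilt}, we find that w.o.p.
\begin{equation}\label{eq:tube}
|X(z,q)|\le C\,\frac{u+m\Psi(\delta)}{\delta'}\le w:=\lceil CJ(\sigma u+\sigma^2)\rceil.
\end{equation}

\emph{Concentration.} Let $\hat Y(q)$ be defined like $Y_b(q)$, using only paths in the tube $\{z:|X(z,q)|\le w\}$. With $q'=(t,3we)$, the variables $\hat Y(q)$ and $\hat Y(q')$ are i.i.d. By \eqref{eq:tube} they equal $Y_b(q)$ and $Y_b(q')$ w.o.p., so by Theorem~\ref{thm:diffusive} they differ by at most $\Lambda\sqrt w$ w.o.p. If $\nu$ is a median of $\hat Y(q)$, then
\[
\bP(|\hat Y(q)-\nu|>r)\le2\,\bP(|\hat Y(q)-\hat Y(q')|>r).
\]
Hence $|Y_b(q)-\nu|\le\Lambda\sqrt w$ w.o.p.

\emph{The centre.} W.o.p.\ the last bound holds for all translates of $Y_b(q)$ by vectors in $[-n^4,n^4]^d$. Put $N=n^2$. Concatenating $N$ point-to-plane geodesics backwards from $(Nt,0)$ shows that $Y_b(Nt,0)\le N(\nu+\Lambda\sqrt w)$. Cutting a geodesic for $Y_b(Nt,0)$ where it first reaches the levels $t,2t,\dots,(N-1)t$ shows that $Y_b(Nt,0)\ge N(\nu-\Lambda\sqrt w)$. By Lemma~\ref{lem:apriori}, all the points involved lie in the box, and $|Y_b(Nt,0)|\le\Lambda\sqrt{Nt+1}\le N$. Thus $|\nu|\le\Lambda\sqrt w+1$, which proves \eqref{eq:induction} for $j$.

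Finally, the ratios $r_j=u_j/\sigma\ge1$ satisfy $r_j\le\Lambda\sqrt{2r_{j+1}}$. So $r_0\le2\Lambda^2r_J^{2^{-J}}\le C\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The bound on $Y_a(n,0)$ is the proposition with $m=n$. The bound on the geodesic is the first inequality of \eqref{eq:tube}, now derived with $b=a$, $u=\Lambda\sigma$ and $\delta'=\delta/2$.
\end{proof}

We record one more consequence. Assume \eqref{eq:LC}, and apply the proposition, Lemma~\ref{lem:allpaths} and \eqref{eq:tilt} to the slopes $a\pm n^{-1/3}e$. W.o.p., for all $z,z'$ within distance $Cn$ of the origin,
\begin{equation}\label{eq:penalty}
\cE_a(z,z')\ge cn^{-1/3}|X(z,z')|-\Lambda n^{1/3}.
\end{equation}

\subsection{Steering to a fixed endpoint}

Now assume both \eqref{eq:LC} and \eqref{eq:UC}. A small change of slope then pushes the geodesic in a chosen direction at a controlled cost.

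\begin{lemma}\label{lem:drift}
Let $K$ be any sufficiently large constant, and put $\delta_m=(\log n)^Km^{-1/3}$. Let $(\log n)^{4K}\le m\le n$, and let $e\in\bR^{d-1}$ be a unit vector. W.o.p., if a geodesic for $Y_{a+\delta_me}(m,0)$ runs from $z$ to $z'=(m,0)$, then
\[
e\cdot X(z,z')\ge cm\delta_m,\qquad|X(z,z')|\le Cm\delta_m,\qquad\cE_a(z,z')\le Cm\delta_m^2.
\]
\end{lemma}

\begin{proof}
Proposition~\ref{prop:bootstrap} bounds $|Y_{b'}(m,0)|$ by $u=\Lambda\sqrt{m\delta_m}$ for $|b'-a|\le2\delta_m$, with $\Lambda$ independent of $K$. So $u=o(m\delta_m^2)$ when $K$ is large. Put $b=a+\delta_me$. By \eqref{eq:tilt},
\[
-u\le\cE_a(z,z')=\cE_b(z,z')+\delta_m\,e\cdot X-m\psi(b)\le u+\delta_m\,e\cdot X-cm\delta_m^2.
\]
This gives the first bound. The second follows as in \eqref{eq:tube}, with $\delta'=\delta_m$. Substituting it into the display gives the third.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}(i)]
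We show that for any $q=(n,y)$ with $|y-nv|\le3n^{2/3}$,
\begin{equation}\label{eq:p2p}
\cE_a(0,q)\le\Lambda n^{1/3}\qquad\text{w.o.p.}
\end{equation}
This is enough. The matching lower bound is \eqref{eq:penalty}, and the bound on $D_n$ follows by applying \eqref{eq:penalty} to both terms of $\cE_a(0,q)=\cE_a(0,z)+\cE_a(z,q)$, for $z$ on a geodesic.

We build a path backwards from $q$. Suppose that it has reached $z'$, and let $D=X(0,z')$. A \emph{move of length $m$} follows the point-to-plane geodesic of slope $a+\delta_mD/|D|$ back through $m$ levels; if $D=0$, any unit vector will do. The slope is a deterministic function of $(z',m)$, so Lemma~\ref{lem:drift} holds w.o.p.\ for all moves from $[-n^2,n^2]^d$ at once.

Put $w_m=m\delta_m$. After a move, the new deviation $D'$ satisfies
\[
|D'|^2\le|D|^2-cw_m|D|+Cw_m^2.
\]
So $|D|$ drops by at least $cw_m$ when it exceeds a large multiple of $w_m$, and never grows by more than $Cw_m$. Hence there are constants $C_1\ge1$ and $N$ such that $N$ or more moves of length $m$ take any $|D|\le2C_1w_m$ to $|D|\le C_1w_m$.

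Let $m_0$ be the least power of two above $(\log n)^{4K}$, and $m_1$ the largest with $(2N+2)m_1\le n$. We can write $n=m_*+\sum_mN_mm$, summing over the powers of two in $[m_0,m_1]$, with $m_0\le m_*<2m_0$ and $N\le N_m\le CN$. Make $N_m$ moves of each length $m$, the longest first. Initially $|D|\le w_{m_1}$, and $w_{2m}\le2w_m$, so we finish on level $m_*$ with $|D|\le C_1w_{m_0}=o(m_*)$. This vertex can be reached from the origin with excess at most $\Lambda$; in the directed model we use here that $v\in(0,1)$. The moves contribute at most $C\sum_mm\delta_m^2\le\Lambda n^{1/3}$, and \eqref{eq:p2p} follows.
\end{proof}

\section{Lower bounds in the directed model}\label{sec:lower}

Fix a slope $a$ and a dual direction $v$. Exchanging $e_1$ and $e_2$ changes the sign of $a$, so we may assume that $a\ge0$. The linear function subtracted in $\cE_a$ is $p\pt{i,j}=p_1i+p_2j$, with $p_1=f(a)+a$ and $p_2=f(a)$. We have
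\begin{equation}\label{eq:p1}
0<p_1<\bar w.
\end{equation}
The upper bound follows from \eqref{eq:martin}, as $p_1=\min_u\{\ell(u)+a(1-u)\}$. For the lower bound, $p_1\ge\ell(v)$, and $\ell(v)>0$ by a union bound over paths because the weights have no atom at $0$.

Let $(S_i)_{i\in\bZ}$ be a random walk, independent of the weights, with $S_0=0$ and steps $p_1\pm1$ of equal probability. For $q=\pt{i,j}$ with $j\ge0$, define
\[
H(q)=\min_{i'\le i}\big\{S_{i'}+L(\pt{i',0},q)\big\}.
\]
By stationarity, $\bE H(q+e_1)=\bE H(q)+p_1$.

\begin{lemma}\label{lem:H}
For $q=\pt{i,j}$ with $0\le i,j\le n$, the minimum is attained, and w.o.p.\ only at indices $i'\ge-Cn$. Also $\bE H(q)^4\le Cn^4$, and w.o.p.\ $|S_{i'}-p_1i'|\le\Lambda|i'|^{1/2}$ for all $|i'|\le Cn$.
\end{lemma}

\begin{proof}
Taking $i'=0$ gives $H(q)\le2n$. For a fixed path from $\pt{i',0}$ to $q$ with $i'<0$, the sum of $S_{i'}$ and its weight has mean at least $(\bar w-p_1)|i'|$. Given $\epsilon>0$, there are at most $e^{\epsilon|i'|}$ such paths once $i'<-Cn$ with $C$ large. By \eqref{eq:p1} and Hoeffding's inequality, the term indexed by $i'$ then exceeds $c|i'|>2n$, except with probability $e^{-c|i'|}$. Summing over $i'$ gives the first claims. The last is Hoeffding's inequality again.
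\end{proof}

\subsection{Opening the interface}

If the two territories are moved apart, a geodesic which crosses the interface picks up exactly one new weight. That weight is independent of everything else, and may be low enough to reverse a close contest.

\begin{proposition}\label{prop:insert}
Let $q=\pt{i,j}$ and $q'=\pt{i+k,j'}$, with $0\le j'\le j$ and $k\ge2$. Then
\[
\bE\big|H(q')-H(q)-\bE[H(q')-H(q)]\big|\ge c\sqrt k,
\]
where $c>0$ depends only on $a$ and the weight distribution.
\end{proposition}

\begin{proof}
Fix $i,j,j'$, and for each $k\ge1$ let $Z_k$ be the centred difference in the statement. By \eqref{eq:p1} we can choose $\eta\in(0,1/2)$ with $\bP(W\le p_1-2\eta)\ge\eta$. We claim that
\begin{equation}\label{eq:reverseheat}
\bE|Z_{k+1}-\kappa|\ge\bE|Z_k-\kappa|+2\eta^2\,\bP(\kappa\le Z_k\le\kappa+\eta),\qquad k\ge1,\ \kappa\in\bR.
\end{equation}

\emph{The new environment.} Consider only the vertices in rows $0,1,2,\dots$ which can reach $q$ or $q'$. For a handicap $\theta\in\bR$, call $z$ \emph{right} if $L(z,q')<L(z,q)+\theta$, and \emph{left} otherwise. By \eqref{eq:crossing}, if $z$ is right then so are $z+e_1$ and $z-e_2$, whenever they are among the vertices considered.

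Inspect the weights in decreasing order of level. The side of a vertex is known before its weight is inspected. Leave the left weights in place, and move each right weight by $e_1$. No two weights receive the same position. Fill the empty positions with fresh weights, so that Lemma~\ref{lem:rearrange} applies.

The right vertices of row $0$ are those with index above some $i_*\ge-\infty$, which is independent of $S$. Let $\zeta$ be a fresh step of the walk. Put $S'_l=S_l$ for $l\le i_*$ and $S'_l=S_{l-1}+\zeta$ for $l>i_*$. Given the weights, $S'$ has i.i.d.\ steps of the correct law and $S'_0$ has mean zero. Let $H'$ be the resulting passage times, and set
\[
F=H(q),\qquad G=H(q'),\qquad F'=H'(q),\qquad G'=H'(q'+e_1)-p_1.
\]
Then $\bE F'=\bE F$ and $\bE G'=\bE G$, and the centred version of $G'-F'$ has the law of $Z_{k+1}$.

\emph{Comparing passage times.} If $G<F+\theta$, the geodesic for $G$ consists of right vertices. Its translate gives $G'\le G+\zeta-p_1$, and $\zeta-p_1$ has conditional mean zero.

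If $F+\theta\le G$, the geodesic for $F$ consists of left vertices, so $F'\le F$. Consider the geodesic for $G$. Once it meets a right vertex it stays right, and it ends at the right vertex $q'$. If it starts on the right, then again $G'\le G+\zeta-p_1$. If it starts on the left, it enters its first right vertex $z$ by an $e_1$ step, and the position $z$ now holds a fresh weight $W'$. Following the left part, then $z$, then the translated right part, gives $G'\le G+W'-p_1$. In either case $G'\le G-2\eta$ with conditional probability at least $\eta$, given the original weights and walk.

Together, these bounds show that
\[
\bE\min\{F'+\theta,G'\}\le\bE\min\{F+\theta,G\}-\eta^2\,\bP(0\le G-F-\theta\le\eta).
\]
With $\theta=\kappa+\bE[G-F]$, this is \eqref{eq:reverseheat}.

\emph{Conclusion.} Write $\phi_l(\kappa)=\bE|Z_l-\kappa|$ and $\phi=\phi_k(0)$. For $l\le k$ we have $|\kappa|\le\phi_l(\kappa)\le\phi_k(\kappa)\le|\kappa|+\phi$, and so $\bP(|Z_l|\le2\phi)\ge1/2$. Integrate \eqref{eq:reverseheat} over $|\kappa|\le2\phi+\eta$ and sum over the indices $1,\dots,k-1$. This gives $2(2\phi+\eta)\phi\ge(k-1)\eta^3$, whence $\phi\ge c\sqrt k$.
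\end{proof}

\subsection{The error in the shape theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
By \eqref{eq:UC} and convexity, $a=\ell'(v)$ and $v$ is dual to $a$. Put $\tilde H=H-p$, so that
\begin{equation}\label{eq:Htilde}
\tilde H(q)=\min_{i'}\big\{S_{i'}-p_1i'+\cE_a(\pt{i',0},q)\big\}.
\end{equation}
The mean $h(j)=\bE\tilde H\pt{i,j}$ does not depend on $i$. Lemmas~\ref{lem:H} and~\ref{lem:apriori} give $\tilde H\pt{0,n}\ge-\Lambda\sqrt n$ w.o.p., and therefore
\begin{equation}\label{eq:liminf}
\liminf_{j\to\infty}h(j)/j\ge0.
\end{equation}

Fix $n$, and let $y=\lceil nv\rceil$ and $r=\lfloor\epsilon n^{2/3}\rfloor$ for a small $\epsilon>0$. For $j\ge0$ put $z=\pt{0,j+r}$, $z'=\pt{r,j}$ and $q=z'+\pt{y,n-y}$. Then
\[
\tilde H(q)\le\min\big\{\tilde H(z)+\cE_a(z,q),\ \tilde H(z')+\cE_a(z',q)\big\}.
\]
As $z$ and $z'$ lie on the same level, the two excesses are independent of $(\tilde H(z),\tilde H(z'))$. For independent $U,U'$ we have $\bE|U+U'|\ge\frac12\bE|U-\bE U|$. Taking expectations and using Proposition~\ref{prop:insert},
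\[
h(j+n-y)\le\tfrac12\big(h(j+r)+h(j)\big)+\Delta-c\sqrt r,
\]
where $\Delta$ is the larger of $\bE\cE_a(0,(n,y))$ and $\bE\cE_a(0,(n,y+r))$. This holds for every $j$, and $n-y>r$. If $\Delta<c\sqrt r$, iteration would force $h$ to decrease linearly, contrary to \eqref{eq:liminf}. So $\Delta\ge c\sqrt r$.

By \eqref{eq:UC}, replacing the linear function in $\cE_a$ by the limit shape changes these two expectations by at most $C(r+1)^2/n$. We are left with at least $(c\sqrt\epsilon-C\epsilon^2)n^{1/3}$, and it remains to fix $\epsilon$ small.
\end{proof}

\subsection{Variance and wandering}

Assume \eqref{eq:LC} and \eqref{eq:UC}. Let $s=\lceil n/2\rceil$, and put $q_r=(n,\lfloor nv\rfloor+r)$ for $0\le r\le n^{2/3}$. For a function $G$ on level $n$, write $I_r(G)=G(q_r)-G(q_0)$. With $\delta=\delta_{n-s}$ as in Lemma~\ref{lem:drift}, define
\[
G^\pm(q)=\min_x\big\{(a\pm\delta)x+L((s,x),q)\big\},\qquad I_r^\pm=I_r(G^\pm).
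\]
These depend only on the levels above $s$, and $\bE I_r^\pm=(a\pm\delta)r$.

\begin{lemma}\label{lem:sandwich}
If the constant $K$ in $\delta$ is large enough, then w.o.p.\ $I_r^-\le I_r(G)\le I_r^+$, both for $G=L(0,\cdot)$ and for $G=H$.
\end{lemma}

\begin{proof}
We first check that the geodesics for $G(q_0)$ and $G(q_r)$ cross level $s$ within $\Lambda n^{2/3}$ of $sv$, with $\Lambda$ not depending on the present $K$. For $L(0,\cdot)$ this follows from \eqref{eq:p2p} and \eqref{eq:penalty}. For $H$, the minimum in \eqref{eq:Htilde} is at most $\Lambda n^{1/3}$ by \eqref{eq:p2p}. Since $|X(\pt{i',0},q_r)|=(1-v)|i'|+O(n^{2/3})$, Lemma~\ref{lem:H} and \eqref{eq:penalty} show that a minimiser satisfies
\[
cn^{-1/3}|i'|-\Lambda|i'|^{1/2}\le\Lambda n^{1/3}.
\]
So $|i'|\le\Lambda n^{2/3}$, the geodesic has excess at most $\Lambda n^{1/3}$, and \eqref{eq:penalty} confines it as before.

Let $z'$ be the vertex on level $s$ of the geodesic for $G(q_0)$, and let $z$ be the start of the geodesic for $G^+(q_r)$. For large $K$, Lemma~\ref{lem:drift} places $z$ to the left of $z'$. The two geodesics therefore meet, and \eqref{eq:crossing} gives
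\[
I_r(G)\le L(z',q_r)-L(z',q_0)\le L(z,q_r)-L(z,q_0)\le I_r^+.
\]
The other bound is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}(ii)]
The upper bounds follow from part (i), since $L_n$ and $D_n$ are at most $n$. All variables below have polynomially bounded fourth moments, so exceptional events contribute $o(1)$ to expectations.

Lemma~\ref{lem:sandwich} gives $\bE|I_r^+-I_r(H)|\le2\delta r+o(1)$. So by Proposition~\ref{prop:insert}, for $r\ge2$,
\begin{equation}\label{eq:Iplus}
\bE|I_r^+-\bE I_r^+|\ge c\sqrt r-4\delta r-1.
\end{equation}
Let $L_n^{(r)}=L((0,r),q_r)$, a translate of $L_n$, and write
\[
L_n^{(r)}-L_n=\big[L(0,q_r)-L(0,q_0)\big]-\big[L(0,q_r)-L((0,r),q_r)\big].
\]
The first bracket is $I_r(L(0,\cdot))$. Up to an error of at most $2$ from the endpoint weights, the second is the same quantity in the environment rotated by $z\mapsto q_r-z$. Let $\tilde I_r^\pm$ be the counterparts of $I_r^\pm$ in that environment. They depend only on levels below $s$, so they form an independent copy of $I_r^\pm$. By Lemma~\ref{lem:sandwich}, w.o.p.
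\begin{equation}\label{eq:twoends}
\big|L_n^{(r)}-L_n-(I_r^+-\tilde I_r^+)\big|\le(I_r^+-I_r^-)+(\tilde I_r^+-\tilde I_r^-)+2.
\end{equation}
Jensen's inequality and \eqref{eq:Iplus} now give
\[
2\,\bE|L_n-\bE L_n|\ge\bE|L_n^{(r)}-L_n|\ge c\sqrt r-8\delta r-4.
\]
Choose $r=\lfloor\epsilon\delta^{-2}\rfloor$ with $\epsilon$ small. Then
\begin{equation}\label{eq:L1}
\bE|L_n-\bE L_n|\ge n^{1/3}/\Lambda,
\end{equation}
which implies the lower bound on the variance.

For the wandering, note that \eqref{eq:twoends} and Theorem~\ref{thm:diffusive} give $|L_n^{(r)}-L_n|\le\Lambda\sqrt r$ w.o.p.\ for $1\le r\le n^{2/3}$. Take $r=3\rho$ with $\rho$ an integer. Let $T$ be the passage time from $0$ to $q_0$ within the tube $\{z:|X(0,z)|\le\rho\}$, truncated to the interval $n\ell(v)\pm\Lambda n^{1/3}$ of part (i). Let $T'$ be its translate by $(0,r)$. These are i.i.d., and $T=L_n$ and $T'=L_n^{(r)}$ outside an event of probability $2\,\bP(D_n>\rho)$ and an exceptional event. Hence
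\[
\bE|L_n-\bE L_n|\le2\,\bE|L_n-T|+\bE|T-T'|\le\Lambda\sqrt\rho+\Lambda n^{1/3}\,\bP(D_n>\rho).
\]
Take $\rho=\lfloor n^{2/3}(\log n)^{-C}\rfloor$ with $C$ large, and compare with \eqref{eq:L1}. We get $\bP(D_n>\rho)\ge1/\Lambda$, and so $\bE D_n\ge n^{2/3}/\Lambda$.
\end{proof}

\appendix
\section{Coarse estimates}\label{app}

\subsection{Square-root bounds}

\begin{lemma}\label{lem:apriori}
The following hold uniformly for $0\le t\le n$ and for $a$ in a compact subset of $\cA$.
\begin{enumerate}
\item[(i)] W.o.p.\ $|Y_a(t,0)|\le\Lambda\sqrt{t+1}$, and $\bE Y_a(t,0)^4\le n^C$. In the directed model these bounds are uniform over all $a\in\bR$.
\item[(ii)] In the undirected model, w.o.p., for all $z,z'\in[-n,n]^d$ we have
\[
c|z-z'|-\Lambda\le L(z,z')\le C|z-z'|+\Lambda,
\]
and every geodesic between them stays within $C|z-z'|+\Lambda$ of $z'$. Every geodesic for $Y_a(t,0)$ stays within $Ct+\Lambda$ of $(t,0)$.
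\end{enumerate}
\end{lemma}

\begin{proof}
In the undirected model we use the theorems of Kesten \cite{Kes} and Alexander \cite{Ale}; see also \cite[Chapter 3]{ADH}. They state that for $z\ne0$ and $0\le u\le c|z|$,
\[
\bP\big(|L(0,z)-\bE L(0,z)|\ge u|z|^{1/2}\big)\le Ce^{-cu},\qquad
0\le\bE L(0,z)-\mu(z)\le C|z|^{1/2}\log(1+|z|).
\]
At distances below $C\log^2n$ we bound $L$ by the weight of a fixed path. A union bound then shows that w.o.p., for all $z'\in[-n,n]^d$ and all $z$, the error $|L(z,z')-\mu(z'-z)|$ is at most $\Lambda|z-z'|^{1/2}$ if $|z-z'|\le n^2$, and at most $|z-z'|^{4/5}$ otherwise. As $\mu$ is a norm satisfying \eqref{eq:coercive}, this gives (ii) and the first part of (i).

For the moment bound, $Y_a(t,0)$ is at most the weight of a straight path. If $Y_a(t,0)<-u$ with $u\ge Cn$, then by \eqref{eq:coercive} some $y$ with $|y|\ge cu$ has $L((0,y),(t,0))\le\mu(t,-y)-c|y|$. This has probability at most $Ce^{-c\sqrt u}$.

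In the directed model, write $Y(t)=Y_a(t,0)$, so that $Y(0)=0$. Changing the weights on one level changes $Y(t)$ by at most $1$. The bounded differences inequality gives
\[
\bE e^{\lambda(Y(t)-\bE Y(t))}\le e^{\lambda^2t/8},\qquad\lambda\in\bR,
\]
and it remains to bound the mean. The sequence $\bE Y(t)$ is subadditive, and it is $o(t)$ by the shape theorem \cite{Mar}, so it is nonnegative. Summing over the positions of a path at the levels $0,t,2t,\dots$ gives, for $\lambda>0$,
\[
e^{-\lambda\bE Y(Nt)}\le\bE e^{-\lambda Y(Nt)}\le\big((t+1)\,\bE e^{-\lambda Y(t)}\big)^N.
\]
Letting $N\to\infty$, we get $\bE Y(t)\le\lambda t/8+\lambda^{-1}\log(t+1)$. Optimising over $\lambda$ gives $\bE Y(t)\le\sqrt{t\log(t+1)}$.
\end{proof}

\subsection{Straight runs in directed geodesics}

\begin{lemma}\label{lem:runs}
In the directed model, uniformly for $a$ in a bounded set and $t\le n$, w.o.p.\ no geodesic for $Y_a(t,0)$ has more than $\Lambda$ equal steps in a row.
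\end{lemma}

\begin{proof}
By symmetry it is enough to treat runs of $e_2$ steps. Initial segments of point-to-plane geodesics are again such geodesics. So by a union bound it suffices to find an $e_1$ step among the last $\Lambda$ steps of a geodesic $\gamma$ for $Y_a(t,0)$, when $t>\Lambda$. For a path $\pi$ ending at $q=(t,0)$, let $N_\pi(r)$ count the $e_1$ steps among its last $r$.

Let $\gamma^{A,R}$ be the point-to-plane geodesic of slope $-A$ from level $t-R$ to $q$. By Lemma~\ref{lem:apriori}, w.o.p.\ each of its final segments has excess at most $\Lambda\sqrt R$ for the slope $-A$, and at least $-\Lambda\sqrt R$ for the slopes $-2A$ and $-A/2$. Subtracting,
\[
\frac rA\big(f(-2A)-f(-A)\big)-\frac{\Lambda\sqrt R}{A}\le N_{\gamma^{A,R}}(r)\le\frac{2r}A\big(f(-A)-f(-A/2)\big)+\frac{\Lambda\sqrt R}{A}.
\]
By \eqref{eq:martin}, $f(-A)=\bar w-(\varsigma^2+o(1))/A$ as $A\to\infty$. Hence there are a constant $A_0>|a|$ and a $\Lambda_0\le\Lambda$ such that, for $A\ge A_0$, w.o.p.
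\begin{equation}\label{eq:runs}
\frac{\varsigma^2r}{3A^2}\le N_{\gamma^{A,R}}(r)\le\frac{3\varsigma^2r}{A^2}\qquad\text{whenever }\Lambda_0A\sqrt R\le r\le R.
\end{equation}

Put $A_j=4^jA_0$, $R_0=t$ and $R_{j+1}=\lceil\Lambda_0A_j\sqrt{R_j}\rceil$. Let $J$ be the first index with $R_{J+1}\ge R_J$, or $\lceil\log_2\log n\rceil$ if that is smaller. In either case $R_J\le\Lambda$, so we may assume that $J\ge1$.

We claim that for $j<J$, the path $\gamma$ lies weakly to the left of $\gamma^{A_j,R_j}$. Point-to-point geodesics are almost surely unique, so it is enough to compare positions on level $t-R_j$. For $j=0$ the order holds because $a>-A_0$. If it holds for $j$ and $j+1<J$, then \eqref{eq:runs} gives
\[
N_\gamma(R_{j+1})\ge\frac{\varsigma^2R_{j+1}}{3A_j^2}>\frac{3\varsigma^2R_{j+1}}{A_{j+1}^2}\ge N_{\gamma^{A_{j+1},R_{j+1}}}(R_{j+1}),
\]
which is the order for $j+1$. Finally, the claim for $j=J-1$ and \eqref{eq:runs} give $N_\gamma(R_J)>0$.
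\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} I. Alevy and A. Krishnan. Negative correlation of adjacent Busemann increments. arXiv:2102.06337.

\bibitem{Ale} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{AW} S. E. Alm and J. C. Wierman. Inequalities for means of restricted first-passage times in percolation theory. \emph{Combin. Probab. Comput.} 8 (1999).

\bibitem{AD} A. Auffinger and M. Damron. A simplified proof of the relation between scaling exponents in first-passage percolation. \emph{Ann. Probab.} 42 (2014).

\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 Years of First-Passage Percolation}. American Mathematical Society, 2017.

\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006).

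\bibitem{BR} M. Bena\"im and R. Rossignol. Exponential concentration for first passage percolation through modified Poincar\'e inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 44 (2008).

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003).

\bibitem{CG} E. Cator and P. Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34 (2006).

\bibitem{Cha} S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math.} 177 (2013).

\bibitem{DH} M. Damron and J. Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe. Sublinear variance in first-passage percolation for general distributions. \emph{Probab. Theory Related Fields} 163 (2015).

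\bibitem{FS} W.-T. Fan and T. Sepp\"al\"ainen. Joint distribution of Busemann functions in the exactly solvable corner growth model. \emph{Probab. Math. Phys.} 1 (2020).

\bibitem{FP} P. A. Ferrari and L. P. R. Pimentel. Competition interfaces and second class particles. \emph{Ann. Probab.} 33 (2005).

\bibitem{Gan} U. Gangopadhyay. Fluctuations of transverse increments in two-dimensional first passage percolation. \emph{Electron. J. Probab.} 27 (2022).

\bibitem{GRS} N. Georgiou, F. Rassoul-Agha and T. Sepp\"al\"ainen. Stationary cocycles and Busemann functions for the corner growth model. \emph{Probab. Theory Related Fields} 169 (2017).

\bibitem{Gra} B. T. Graham. Sublinear variance for directed last-passage percolation. \emph{J. Theoret. Probab.} 25 (2012).

\bibitem{GQ} Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. Preprint, 2024.

\bibitem{HP} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).

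\bibitem{HHF} D. A. Huse, C. L. Henley and D. S. Fisher. Huse, Henley, and Fisher respond. \emph{Phys. Rev. Lett.} 55 (1985).

\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem{Joh} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{Kes} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Mar} J. B. Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.} 32 (2004).

\bibitem{McK} S. McKeown. The Busemann process and steep highways in directed first passage percolation. arXiv:2510.19159.

\bibitem{Nak} S. Nakajima. Divergence of non-random fluctuation in first passage percolation. \emph{Electron. Commun. Probab.} 24 (2019).

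\bibitem{New} C. M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians}. Birkh\"auser, 1995.

\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, 2026.

\end{thebibliography}
\end{document}
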